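# Every local equivalence class in Khovanov cohomology comes from a knot

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khovanov cohomology with potential $x^2-Hx$, reduced at a root, assigns to a knot a complex over $\mathbb Z[H]$. The local equivalence class of this complex gives a homomorphism from the smooth concordance group to an algebraically defined group, and the Rasmussen invariants over all fields factor through it. Only a small part of its image has been known.

We prove that this homomorphism is surjective. The proof uses a tangle of three twisted bands whose complex approximates a homotopy pullback.

## 1. Introduction

### 1.1. History

Khovanov cohomology depends on the choice of a quadratic polynomial $\partial w$, the *potential*. Lee [Lee05] studied a potential with distinct roots, and Rasmussen [Ras10] extracted from it his concordance homomorphism $s$. Over a fixed field, all potentials with distinct roots give the same invariant [MTV07].

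Lewark and Lobb [LL16] discovered that this rigidity fails for potentials of higher degree. Their idea was to let the potential vary and to reduce the cohomology at one of its roots. Each choice yields a concordance homomorphism, and all of these can be read off from one complex over the ring of coefficients of the potential. In [LL19] they obtained a concordance invariant from that complex itself.

In degree two there is still room to vary if one works over the integers. Let $R=\mathbb Z[H]$, take $\partial w=x^2-Hx$, and reduce at the root $0$. This assigns to a knot $K$ a complex $C(K)$ of graded $R$-modules, where $H$ has quantum degree $-2$ [BN05, Kho06]. Its specializations really do differ: an example of Seed shows that $s$ depends on the characteristic [LS14].

**Definition 1.1.** A bounded cochain complex of finitely generated free graded $R$-modules, supported in even quantum degrees, is *knot-like* if inverting $H$ makes it homotopy equivalent to $R[H^{-1}]$ in cohomological degree $0$.

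A cochain map is *local* if it preserves both gradings and becomes a quasi-isomorphism when $H$ is inverted. Two complexes are *locally equivalent* if there are local maps between them in both directions.

**Theorem 1.2** (Lewark [Lew24], Dunfield–Lipshitz–Schütz [DLS23]). *The local equivalence classes of knot-like complexes form an abelian group $\mathcal Z$ under tensor product, with inverses given by duals. The assignment $K\mapsto[C(K)]$ is a homomorphism*
$$\mathcal S:\mathcal C\longrightarrow\mathcal Z$$
*from the smooth concordance group. The Rasmussen invariant over every field factors through $\mathcal S$.*

This leaves a geography problem: which classes are taken by knots? What is known comes from calculations on individual knots. These show that the Rasmussen invariants in a few small characteristics are independent [Sch22, LZ24, DLS23]. Recently Lipshitz [Lip26] found summands $\mathbb Z^\infty$ in Khovanov local equivalence groups, and verified that at least six further homomorphisms are independent on knots. We solve the problem.

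**Theorem 1.3.** *Every knot-like complex is locally equivalent to $C(K)$ for some knot $K$. That is, $\mathcal S$ is surjective.*

Thus any question about the values of invariants that factor through $\mathcal Z$ is a question of algebra. For instance, a family of homomorphisms on $\mathcal Z$ that is linearly independent remains so on knots. The proof is constructive and uses no computer calculation.

### 1.2. A first example

Fix a prime $p$. Take generators $a,b,c$ in bidegrees $(-1,-2)$, $(0,-2)$, $(0,0)$, and put $da=pb+Hc$. This complex is knot-like. Its Rasmussen invariant is $-2$ in characteristic $p$ and $0$ otherwise.

The parts of quantum degree $0$ and $-2$ each have cohomology $\mathbb Z$, and $H$ maps the first to the second with degree $\pm p$. So the complex describes a filtered space, the mapping cylinder of a degree $p$ map of spheres. For $p=2$ the reader may picture a Möbius band and its boundary.

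Every knot-like complex describes a filtered space in this way. We shall encode the space by two graphs on a common vertex set. Each vertex then becomes a small unknot, and each edge becomes a tangle that ties two of these unknots together.

### 1.3. Summary

In Section 2 we study twisted bands. The main point is Proposition 2.4, which places one explicit tangle between two homotopy pullbacks. Section 3 associates a complex to a pair of cubes with marked faces and realizes it by a knot. Section 4 shows that these complexes represent all of $\mathcal Z$.

Our setting resembles that of [LL16] in the use of an indeterminate potential reduced at a root, so that a handle acts as the scalar $\partial w'(0)=-H$. From that paper we take the choice of building block: the antiparallel full twist, whose complex is very small (an observation going back to Krasner [Kra09]).

The complexes $P$ and $Q$ below are the projectors of Rozansky [Roz10] and Cooper–Krushkal [CK12]. The homotopies that slide dots through crossings are standard, see [HN13]. The cubical complexes of Section 3 are modelled on polyhedral products [BP15].

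### 1.4. Conventions

We use Bar-Natan's tangle complexes [BN05], over the category of dotted cobordisms in which two dots equal $H$ times one dot. These complexes are invariant up to homotopy, are compatible with planar gluing, and are dualized by mirroring. A tube between sheets with dots $x_p,x_q$ equals $x_p+x_q-H$.

We write the same symbol for a tangle and its complex. Knots are long knots, and reduction sets the dot on the long strand to $0$. Positive crossings lie in cohomological degrees $0$ and $1$. We write $q^j$ for a quantum shift, put $X[k]^i=X^{i+k}$, and underline degree $0$. The *fibre* of a map is its cone shifted by $[-1]$.

All complexes are bounded below and finite in each degree. We use Gauss elimination [BN07] in the following form. The pieces of a filtered complex may be replaced by homotopy equivalent ones, provided that only finitely many pieces contribute to each degree.

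## 2. Twisted bands

### 2.1. One band

A *band* is a pair of parallel, oppositely oriented strands. Write $I$ for the plain band and $E$ for the band cut in two, a cap facing a cup. Write $\tau$ for the full twist with two positive crossings. The product $XY$ means $X$ followed by $Y$ along the band.

Let $x_p,x_q$ be dots on the two arcs of $E$, and put
$$P=\Big[\ \underline{qE}\xrightarrow{x_p-x_q}q^3E\xrightarrow{x_p+x_q-H}q^5E\xrightarrow{x_p-x_q}\cdots\Big].$$
For $m\ge1$ there is the standard formula
$$\tau^m\simeq\Big[\ \underline{qE}\to q^3E\to\cdots\to q^{4m-1}E\xrightarrow{\text{saddle}}q^{4m}I\ \Big],$$
whose first $2m$ terms are those of $P$ (see [BN07], and compare [LL16, Section 5]). We use this model for $\tau^m$ and its dual for $\tau^{-m}$.

A saddle defines cochain maps $I\to\tau^m$ and $I\to P$. The second factors through the first by the map $\tau^m\to P$ that is the identity on each $E$ and a saddle on $I$. Dually there is a map $\tau^{-m}\to I$. For reasons of degree, $I\to\tau^m$ generates the group $\mathbb Z$ of homotopy classes of bidegree $(0,0)$. This stays true if a further strand runs alongside.

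Let $Q$ be the fibre of $I\to P$, which lies in degrees $\ge0$. Let $U_m$ be the cone of $\tau^{-m}\to I$. A complex *kills turnbacks* if capping off either end of the band makes it contractible.

**Lemma 2.1.** *The complexes $Q$ and $U_m$ kill turnbacks. If $X$ kills turnbacks, then $XP\simeq0\simeq PX$, and $X\tau^m\simeq X[-2m]$ up to a quantum shift, for all $m\in\mathbb Z$.*

*Proof.* Capping off $Q$ creates a circle in each term $E$. Let $x$ be a dot on this circle and $x_p$ a dot on the remaining arc. The first map takes $1$ to $x+x_p-H$. The later maps multiply alternately by $\pm(x-x_p)$ and $x+x_p-H$. These polynomials are monic in $x$ and their product is $x^2-Hx$, so the complex is split exact.

The fibre of $\tau^m\to P$ is a shift of $Q$. Hence the fibre of $I\to\tau^m$ kills turnbacks, and so does its dual $U_m$. For the last claims, filter $P$ and $\tau^m$ by their terms and use $XE\simeq0\simeq EX$. ∎

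### 2.2. Sites

A *site* in a knot diagram is a disc in which the diagram is $I$. We may fill a site with any of the complexes above.

**Lemma 2.2.** *Let every site of a knot diagram be filled with $P$ or a power of $\tau$.*

1. *The maps $I\to\tau^m\to P$ and $\tau^{-m}\to I$, applied at one site, are local. In particular, filling a site with $Q$ gives a complex that is acyclic once $H$ is inverted.*
2. *Suppose that replacing some of the twists by $E$ again leaves a knot. If these twists are positive, the projection onto their terms $qE$ is local. If they are negative, the inclusion of their terms $q^{-1}E$ is local.*

*Proof.* In any given degree we may replace $P$ by $\tau^m$ with $m$ large. We are then comparing complexes of knots. After inverting $H$, the cohomology of each is generated by Lee's cocycle, which lies in the degree $0$ term of every twist. Each of the maps takes Lee's cocycle to a unit multiple of Lee's cocycle. ∎

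An *arrow* is a cochain map $X_0\to X_1$. Two arrows are *equivalent* if they are joined by a homotopy commutative square of homotopy equivalences. Placing the same arrow at two sites, we form the total complexes
$$\operatorname{Pb}=\big[\,\underline{(X_0,X_1)\oplus(X_1,X_0)}\to(X_1,X_1)\,\big],$$
$$\operatorname{Po}=\big[\,(X_0,X_0)\to\underline{(X_1,X_0)\oplus(X_0,X_1)}\,\big].$$
These are the homotopy pullback and pushout. Replacing either arrow by an equivalent one does not change their homotopy types.

A *wired diagram* $D$ is a knot diagram whose sites are grouped into pairs, each pair being declared positive or negative. We insert $\operatorname{Pb}(I\to P)$ at every positive pair and $\operatorname{Po}(\tau^{-2}\to I)$ at every negative pair. Write $\mathcal W(D)$ for the resulting complex.

**Lemma 2.3.** *An isotopy of the knot together with its sites induces a homotopy equivalence of $\mathcal W(D)$. It is a finite composite of equivalences, each supported in a small disc.*

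*Proof.* By the Reidemeister theorem for ribbon graphs [RT90], we need Reidemeister moves away from the sites and one further move, which passes a strand over or under a site. Let $T$ be the braid in which a strand crosses the band. We must compare an arrow placed before $T$ with the same arrow placed after $T$.

A cap can be pulled through $T$, so $QTP\simeq0\simeq PTQ$. Therefore $PT\to PTP\leftarrow TP$ are equivalences, and they commute with the maps from $T$. This deals with $I\to P$.

An isotopy gives $\tau^2T\simeq T\tau^2$. As $T$ is invertible, the maps $T\to\tau^2T$ and $T\to T\tau^2$ each generate the group $\mathbb Z$ of homotopy classes of bidegree $(0,0)$. So they correspond up to sign. Dualizing deals with $\tau^{-2}\to I$. ∎

### 2.3. Three bands

Consider three bands, numbered $0,1,2$, which leave a common planar junction. This is a crossingless tangle of three arcs, each arc providing one edge of each of two bands. Write $\langle X_0,X_1,X_2\rangle$ for the result of inserting $X_i$ in band $i$. Put
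$$W=\langle\tau^{-6},\tau^{6},\tau^{6}\rangle .$$
If band $1$ or band $2$ is cut, then the other two bands merge and their twists cancel. We form $\operatorname{Pb}$ and $\operatorname{Po}$ using sites on bands $1$ and $2$.

**Proposition 2.4.** *There are cochain maps of bidegree $(0,0)$*
$$\operatorname{Pb}(I\to\tau^2)\xrightarrow{\ \alpha\ }W\xrightarrow{\ \beta\ }\operatorname{Pb}(I\to P).$$
*They are local when applied inside a knot diagram whose other sites are filled as in Lemma 2.2.*

*Proof.* Write $P_i$ for the operation of appending $P$ to the outer end of band $i$. Write it also for the result of doing this to the crossingless tangle.

We first claim that $P_2W\simeq P_2$. Filter by the terms of $P$. Each piece is $W$ with band $2$ cut, and so is equivalent to the single crossingless tangle $\langle I,I,E\rangle$. After Gauss elimination only maps between consecutive pieces remain, for reasons of degree. They are the original polynomials in the two dots, transported by this equivalence. One dot is at the boundary already. The other slides to the boundary through an even number of crossings, each of which replaces $x$ by $H-x$ up to homotopy. So the polynomials are unchanged, which proves the claim.

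We thus have equivalences $\varphi_i:P_iW\to P_i$ for $i=1,2$. The equivalences $P_1\varphi_2$ and $P_2\varphi_1$ differ by a self-equivalence of $P_1P_2$, and we claim that this is $\pm1$.

In degree $k$, the complex $P_1P_2$ consists of $k+1$ copies of $q^{2k+2}\langle I,E,E\rangle$. So an endomorphism of bidegree $(0,0)$ is a sequence of integer matrices. The rows of each differential are linearly independent over $\mathbb Z$, because the two entries in any column involve the dots on different outer caps. Hence the endomorphism is determined by its degree $0$ component, and is a scalar.

After changing the sign of $\varphi_1$ if necessary, we obtain an equivalence of pullbacks
$$\big[\,P_1W\oplus P_2W\to P_1P_2W\,\big]\simeq\operatorname{Pb}(I\to P).$$
Let $\beta$ be the natural map from $W$ to the left-hand side. By Lemma 2.1, and ignoring quantum shifts, its fibre is
$$\langle\tau^{-6},\tau^6Q,\tau^6Q\rangle\simeq\langle\tau^{-6},Q,Q\rangle[-24].$$
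This lies in degrees $\ge12$, so the cone of $\beta$ lies in degrees $\ge11$. But $\operatorname{Pb}(I\to\tau^2)$ lies in degrees $\le9$. Therefore its natural map to $\operatorname{Pb}(I\to P)$ lifts through $\beta$, up to homotopy, and we let $\alpha$ be a lift.

Lemma 2.2(1) shows that $\beta$ and $\beta\alpha$ are local. Hence so is $\alpha$. ∎

Dualizing $\alpha$ gives a map for the mirror tangle,
$$\overline W\longrightarrow\operatorname{Po}(\tau^{-2}\to I).$$
It is local whenever the other sites are filled with twists.

## 3. Knots from pairs of cubes

### 3.1. Cubical models

Let $\Box^+$ and $\Box^-$ be cubes, that is, finite products of unit intervals. A cube counts as one of its own faces. Fix a finite list of *conditions* $(F_k^+,F_k^-)$, where $F^\pm_k$ is a face of $\Box^\pm$. Repetitions are allowed.

We give a pair of faces $(F^+,F^-)$ a weight, in one of two ways:
$$\text{lower type:}\quad w(F^+,F^-)=-\#\{k: F^+\subset F_k^+,\ F^-\not\subset F_k^-\},$$
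$$\text{upper type:}\quad w(F^+,F^-)=+\#\{k: F^+\not\subset F_k^+,\ F^-\subset F_k^-\}.$$
The pairs of faces form a basis of the cellular complex $\operatorname{Hom}(C_*\Box^+,C_*\Box^-)$, in which $(F^+,F^-)$ has degree $\dim F^+-\dim F^-$. The differential enlarges $F^+$ or shrinks $F^-$. So the pairs of weight at least $m$ span a subcomplex $M^m$.

The *cubical model* $M$ is the graded $R$-complex whose part in quantum degree $2m$ is $M^m$, with $H$ acting by the inclusions $M^m\subset M^{m-1}$. It is free, with one generator in quantum degree $2w$ for each pair of faces. Dualizing exchanges the two cubes and the two types.

Let $G^\pm$ be the graph whose vertices are the conditions, with $k$ joined to $l$ when $F_k^\pm\cap F_l^\pm=\emptyset$.

**Lemma 3.1.** *The homotopy type of $M$ depends only on its type and on the graphs $G^+$ and $G^-$.*

*Proof.* Faces of a cube that meet pairwise have a common point. So $G^-$ determines which intersections $\bigcap_{k\in\sigma}F^-_k$ are non-empty, and these are contractible.

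Given a second family of faces $F'_k\subset\Box'$ with the same graph, compare both families with $F_k^-\times F'_k\subset\Box^-\times\Box'$. Projection to either factor does not decrease weights. For fixed $F^+$ and $m$, the faces of weight at least $m$ form a union of intersections as above, indexed by the same sets $\sigma$ for all three families. By Mayer–Vietoris, projection is a homology isomorphism on this union. Filtering by $\dim F^+$ shows that it induces an equivalence of models.

The case of $\Box^+$ is dual. ∎

We may therefore assume that $\Box^\pm$ has one coordinate for each edge of $G^\pm$, the two ends of the interval being labelled by the two ends of the edge. The face $F_k^\pm$ is then given by setting to $k$ the coordinates of all edges at $k$.

**Theorem 3.2.** *Every cubical model is locally equivalent to the complex of a knot.*

The proof occupies the rest of this section.

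### 3.2. The construction

**Blocks.** Mark points $1<2<3<4$ on a horizontal line. Perform surgery along a flat band from $1$ to $3$ above the line, and along a flat band from $2$ to $4$ below it. The result is a long unknot. Call one band the *$+$ band* and the other the *$-$ band*. Each has an *outer edge*, which leads directly to an end of the long knot.

Write $B(X,Y)$ for the complex obtained by inserting $X$ in the $+$ band and $Y$ in the $-$ band. Then $B(E,E)=R$. If one band is $I$, the other ends in a cap, so
$$B(I,X)\simeq0\simeq B(X,I)\quad\text{whenever $X$ kills turnbacks.}\tag{1}$$

A *block* of lower type has a fixed twist $\tau^{-1}$ in its $+$ band. A block of upper type has a fixed twist $\tau$ in its $-$ band. Let $J$ be a row of identical blocks, of the same type as $M$, with one block for each condition.

For each edge $\{k,l\}$ of $G^\pm$, put a site on the $\pm$ band of block $k$ and a site on the $\pm$ band of block $l$. Declare these two sites a pair of sign $\pm$. This makes $J$ a wired diagram.

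**Bridges.** For each such pair we perform surgery along two further oriented bands, called *bridges*. Their feet lie on outer edges.

- The first bridge runs from just after the site on block $k$ to just before the site on block $l$, in the sense of the orientation.
- The second runs from just before the site on block $k$ to just after the foot of the first bridge on block $k$.

The bridges are embedded disjointly and otherwise arbitrarily. Each receives the extra twists $\tau^{\pm\ell}$, according to the sign of the pair, where $\ell$ will be large.

The second bridge splits off a circle and the first rejoins it. So after adding the bridges of any set of pairs we still have a knot. Let $J'$ be the wired diagram with all bridges added. Let $b$ be the number of positive bridges minus the number of negative ones; it is even.

**The knot.** In $J'$, the two sites of each pair are joined by an arc of the knot that meets no other site, namely an edge of the first bridge. A neighbourhood of the two sites and this arc is a copy of $\langle I,I,I\rangle$, with the sites on bands $1$ and $2$. These balls are disjoint.

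Replace each ball by $W$ if the pair is positive and by $\overline W$ if it is negative. This does not change how the strands are connected, so we obtain a knot $K$.

Draw $K$ with every ball in standard position. Apply Proposition 2.4, first to the copies of $\overline W$ and then to those of $W$. Together with Lemma 2.3, this gives a local map
$$C(K)\longrightarrow\mathcal W(J').\tag{2}$$

### 3.3. Removing the bridges

**Lemma 3.3.** *If $\ell$ is large, there is a local map $\mathcal W(J')\to q^b\,\mathcal W(J)$.*

*Proof.* Collect the extra twists of each bridge in a disc, so that the rest of the diagram does not depend on $\ell$. Project each positive bridge onto its term $qE$. This is local by Lemma 2.2(2). Call the resulting complex $\mathcal N$.

The summands of $\mathcal N$ in which every negative bridge is in one of its terms $E$ form a subcomplex $\mathcal N_E$. Let $D$ be the wired diagram with all bridges cut; it is isotopic to $J$. Then $\mathcal N_E$ is a sum of shifted copies of $\mathcal W(D)$, indexed by a *depth* $0\le i<2\ell$ for each negative bridge.

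Shade the regions of $D$ in chequerboard fashion. For a point $p$ of the knot, put $\xi_p=x_p$ if the region on its left is shaded, and $\xi_p=H-x_p$ otherwise. Let $p,q$ be the two tips of a cut negative bridge. Up to sign, the differential from depth $i$ to depth $i-1$ is
$$f_i=\xi_p-\xi_q\quad(i\text{ odd}),\qquad f_i=\xi_p+\xi_q-H\quad(i\text{ even}).$$
This formula defines a complex for any positions of the points $p$ and $q$. We now show that they can be moved.

Suppose that $p$ and $p'$ lie on one strand, on opposite sides of a crossing. The reversed saddle at that crossing gives, with a suitable sign, a homotopy $h$ which commutes with dots and satisfies
$$dh+hd=\xi_p-\xi_{p'},\qquad(\xi_p+\xi_{p'}-H)\,h=0.\tag{3}$$
Write $ce_i$ for an element at depth $i$, absorbing the other bridges into $c$. The differential is then $ce_i\mapsto(-1)^i\,dc\,e_i+f_ic\,e_{i-1}$. Let $f'_i$ be formed with $p'$ in place of $p$. We have
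$$f_i-f_i'=\xi_p-\xi_{p'},\qquad f_i+f'_{i-1}=\xi_p+\xi_{p'}-H .$$
It follows from (3) that
$$\Phi(ce_i)=ce_i+(-1)^{i+1}hc\,e_{i-1},\qquad e_{-1}=0,$$
is an isomorphism from the complex formed with $p$ to the complex formed with $p'$. The point $q$ is moved in the same way.

Points can also be moved through a negative site. To see this, draw $\tau^{-2}$ with four crossings, and draw $I$ by changing two of them. A change from a negative to a positive crossing induces a map $\kappa$, which is the difference of the two dots on the oriented resolution and zero elsewhere. The composite of two such maps takes Lee's cocycle to a unit multiple of Lee's cocycle. So it generates the homotopy classes of bidegree $(0,0)$, and is equivalent to our arrow $\tau^{-2}\to I$. At a changed crossing we have $\kappa h=0=h\kappa$. Hence (3) holds on all of $\mathcal W(D)$ for these four crossings too.

The tips of the negative bridges are attached to outer edges of $-$ bands. So we can move them all to the arcs between the blocks, or at the two ends of the row, without meeting a positive site.

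Next we carry $D$ to the standard diagram of $J$ by Lemma 2.3. We use $\Phi$ whenever a strand passes one of our points. All the other moves commute with the $\xi_p$ and preserve depths.

In the standard diagram, the arcs between the blocks lie on the long strand in every resolution. Hence all the $\xi_p$ are equal and every $f_1$ vanishes. Projection to depth zero is then a cochain map. Altogether we have constructed
$$g:\mathcal N_E\longrightarrow q^b\,\mathcal W(J),$$
and its restriction to depth zero is a homotopy equivalence.

The number $n_0$ of times that we used $\Phi$ does not depend on $\ell$, and each use lowers a depth by at most one. So $g$ vanishes on any summand with a depth greater than $n_0$.

Take $2\ell-1>n_0$. A summand of $\mathcal N$ outside $\mathcal N_E$ can map into $\mathcal N_E$ only at a depth $2\ell-1$. Therefore $g$ extends by zero to a cochain map on $\mathcal N$. The inclusion of depth zero into $\mathcal N$ is local by Lemma 2.2(2), and so the extension is local. ∎

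### 3.4. Simplifying the blocks

The complex $\operatorname{Pb}$ has the shape of the cellular cochains of an interval, and $\operatorname{Po}$ has the shape of its cellular chains. At an endpoint one site is filled with $I$. On the open interval neither is.

So $\mathcal W(J)$ is a total complex indexed by pairs of faces $(F^+,F^-)$, and each of its terms is a tensor product over the blocks. Call a band *active* if all its sites are filled with $I$. The $\pm$ band of block $k$ is active exactly when $F^\pm\subset F_k^\pm$.

The model $M$ is the same total complex with block $k$ replaced by $q^{2w_k}R$, where $w_k$ is the contribution of condition $k$ to the weight. The maps between these modules are powers of $H$.

**Lemma 3.4.** *There is a zigzag from $\mathcal W(J)$ to $M$ in which forward maps are local and backward maps are quasi-isomorphisms.*

*Proof.* Each block is a commutative diagram of complexes, indexed by the fillings of its sites. It suffices to find such a zigzag for each block, consisting of strictly commuting maps of diagrams. By Lemma 2.2 the arrows within a block are local. So a map between blocks is local everywhere once it is local at one filling.

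We first reduce to at most one site on each band. A band without sites is always active and needs no attention.

Suppose that the $+$ band has $a\ge1$ sites. Map every inactive filling to $P^a$. The arrow $I\to P$ maps to the arrow $I\to P^a$, and this is an equivalence because $PQ\simeq0$.

Suppose that the $-$ band has $a\ge1$ sites. Replace each arrow by the inclusion of $\tau^{-2}$ in the mapping cylinder $\tilde I\simeq I$, whose quotient is $U_2$. Every inactive filling is then a subcomplex of
$$Z=\ker\big(\tilde I^{\,a}\to U_2^{\,a}\big).$$
By Lemma 2.1, $U_1\tau^{-2}\simeq U_1[4]$ lies in degrees $\le-4$, whereas $U_1$ lies in degrees $\ge-3$. So the map $U_1\tau^{-2}\to U_1$ is null-homotopic, and $U_1\to U_1U_2$ has a homotopy retraction. Using this $a$ times, we factor $I\to U_1$ up to homotopy as
$$I\to U_2^{\,a}\to U_1U_2^{\,a}\to U_1 .$$
Consequently $Z\to I$ lifts to $\tau^{-1}$ up to homotopy. Since $Z\subset\tilde I^{\,a}$ is split in each degree, a homotopy of $\tilde I^{\,a}\to I$ turns this into a strict map from the arrow $Z\to\tilde I^{\,a}$ to the arrow $\tau^{-1}\to I$.

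We are left with a square, formed by $I\to P$ on the $+$ band and $\tau^{-1}\to I$ on the $-$ band.

*Lower type.* The last vertex of the square is $B(\tau^{-1}P,I)$, which is equivalent to $R$ by (1). Composing with an equivalence, we map the whole square to the constant square $R$.

The first vertex is $B(\tau^{-1},\tau^{-1})$, and its term in degree $0$ is $q^{-2}R$. By homogeneity, the map from this vertex lands in $HR\cong q^{-2}R$. This is the vertex where the $+$ band is active and the $-$ band is not, so we have the required map.

*Upper type.* The first vertex is $B(I,\tau\tau^{-1})\simeq R$. Both arrows leaving it are equivalences, by (1). The last vertex is $B(P,\tau)$, and we replace it by its quotient $B(qE,qE)=q^2R$. This projection is local by Lemma 2.2(2).

Choose an equivalence from $R$ to the first vertex. The composite $R\to q^2R$ is local, so it is $\pm H$. Hence the square with $R$ at three vertices and $q^2R$ at the last maps to our new square by an equivalence at every vertex. The last vertex is the one where the $-$ band is active and the $+$ band is not, as required. ∎

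*Proof of Theorem 3.2.* Combine (2) with Lemmas 3.3 and 3.4. Since $C(K)$ is bounded and free, the zigzag yields a local cochain map
$$C(K)\to q^bM.$$

The mirror image of $K$ arises from the same construction, with the two graphs exchanged and the type reversed. Its model is the dual $M^*$, and $b$ is replaced by $-b$. Take $\ell$ large enough for both knots. We then have a local map $C(K)^*\to q^{-b}M^*$, whose dual is a local map
$$q^bM\to C(K).$$

Finally, the two trefoils are locally equivalent to $q^{\pm2}R$. So connected sum with trefoils removes the even shift $b$. ∎

## 4. Every class is cubical

We begin by turning a sequence of complexes into a filtered space. For a simplicial complex $X$ and a set of vertices $V'$, write $X[V']$ for the full subcomplex on $V'$.

**Lemma 4.1.** *Let $C_1\to\dots\to C_r$ be bounded complexes of finitely generated free abelian groups, with $C_r\simeq\mathbb Z$ in degree $0$. There are an integer $d$, a finite simplicial complex $X$ with vertex set $V$, non-empty subsets $V_1\subset\dots\subset V_r=V$, and a subset $V_0\subset V$ of size $d+2$, with the following properties.*

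1. *$X[V_0]$ is the boundary of a simplex, and its inclusion in $X$ is a homology isomorphism.*
2. *Place dimension $i$ in cohomological degree $d-i$. Then there are equivalences $C_j\to\widetilde C_*(X[V_j])$ that commute with the maps of the two sequences up to homotopy.*

*Proof.* Each $C_j$ is equivalent to a sum of two-term complexes with injective differential, one for each cohomology group. For $d$ large, each of these is the reduced cellular complex of a Moore space. We take this space to be the suspended cone of a map between wedges of spheres. Let $Y_j$ be the wedge of the Moore spaces belonging to $C_j$, with $Y_r=S^d$.

A non-zero cochain map between two such two-term complexes is of one of two kinds. If they lie in the same degrees, it is a commutative square, and is induced by a map of cones. Otherwise it takes the top cells of the source to the bottom cells of the target, and is induced by collapsing the bottom cells of the source. Adding these maps by means of the suspension coordinate, we realize each $C_j\to C_{j+1}$ by a map $Y_j\to Y_{j+1}$.

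Triangulate $Y_r$ as the boundary of a simplex with vertex set $V_0$. Working backwards, replace each $Y_j$ by a simplicial complex fine enough that its map to $Y_{j+1}$ can be made simplicial. Let $X$ be the union of the simplicial mapping cylinders, and let $V_j$ consist of the vertices of $Y_1,\dots,Y_j$. Then $X[V_j]$ deformation retracts to $Y_j$, and $X[V_0]=Y_r$. ∎

**Proposition 4.2.** *Up to an even quantum shift, every knot-like complex is locally equivalent to a cubical model.*

*Proof.* Shift the given complex $C$ so that its generators lie in quantum degrees $2,4,\dots,2r$. Let $C_j$ be its part in quantum degree $2(r+1-j)$, and apply Lemma 4.1 to the maps $H:C_j\to C_{j+1}$. These maps are split injective in each degree, so we can make the equivalences of that lemma commute strictly.

Let $\Box^-=[0,1]^V$. For $\sigma\subset V$, write $\Box_\sigma$ for the face on which the coordinates outside $\sigma$ vanish. Put $\Box^+=\Box_{V_0}$.

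Let $A$ be the subcomplex of $\Box^-$ consisting of all faces except those $\Box_\sigma$ for which $\sigma$ is not a simplex of $X$. (The empty set counts as a simplex.) Note that $A$ contains $\partial\Box^+$.

We take the model of lower type with the following conditions:

- $(\Box^+,\Box_{V_j})$, once for each $j=1,\dots,r$;
- $(\Box^+,F)$, repeated $r+1$ times, for each face $F$ in $A$;
- $(F,F)$, repeated $c$ times, for each facet $F$ of $\Box^+$.

Here $c$ is the total number of conditions of the first two kinds. Shift the model $M$ by adding $c$ to all weights. The weight of $(F^+,F^-)$ becomes
$$n_1+(r+1)\,n_2-c\,n_3 ,$$
where

- $n_1$ counts the $j$ with $F^-\subset\Box_{V_j}$, so that $1\le n_1\le r$;
- $n_2$ counts the faces in $A$ that contain $F^-$;
- $n_3$ counts the facets of $\Box^+$ that contain $F^+$ but not $F^-$.

Since $n_1+(r+1)n_2\le c$, the weight is at least $1$ exactly when $n_3=0$. This means that either $F^+=\Box^+$ or $F^-\subset F^+$. Among these pairs, the weight is at least $r+1$ exactly when $F^-\subset A$.

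Let $S\subset N\subset M$ be the free subcomplexes generated by the pairs of weight at least $r+1$ and at least $1$, respectively. We establish three facts about them.

*First, $N/S\simeq C$.* The generators of $N/S$ are the pairs $(\Box^+,\Box_\sigma)$ with $\sigma\notin X$. Such a pair has weight $n_1$ and cohomological degree $d+2-|\sigma|$. So in quantum degree $2(r+1-j)$, the complex $N/S$ is the chain complex of the full simplex on $V_j$ relative to $X[V_j]$. The full simplex is acyclic. Hence this is equivalent to $\widetilde C_*(X[V_j])$, naturally in $j$, and with the degrees of Lemma 4.1(2).

*Second, $N\to M$ is local.* We must compare $M^1$ with the whole of $\operatorname{Hom}(C_*\Box^+,C_*\Box^-)$. In both, the faces $F^-$ allowed for a fixed $F^+$ form a cube. Filtering by $\dim F^+$ shows that the inclusion is a quasi-isomorphism. It also shows that the cohomology is $\mathbb Z$, generated by the inclusion map $\iota:C_*\Box^+\to C_*\Box^-$.

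*Third, $M^{r+1}$ is acyclic.* The quotient $M^1/M^{r+1}$ is the chain complex of the simplex on $V$ relative to $X$. The image of $\iota$ in it is the simplex $V_0$, which generates the homology by Lemma 4.1(1). So $M^1\to M^1/M^{r+1}$ is a quasi-isomorphism, and the claim follows. In particular, $S$ is acyclic in all quantum degrees $\le2(r+1)$, and $N\to N/S$ is local.

We now produce the two local maps. The generators of $N/S$ lie in quantum degrees where $S$ is acyclic. So the connecting map $N/S\to S[1]$ is null-homotopic, and $N\to N/S$ has a homotopy section. This gives a local map
$$C\to N\to M.$$

In the other direction, the obstruction to extending $N\to N/S$ over $M$ is a map $(M/N)[-1]\to N/S$. The generators of $M/N$ lie in quantum degrees $\le0$, where $N/S$ agrees with $(N/S)[H^{-1}]$. So homotopy classes of such maps are unchanged by inverting $H$. But $(M/N)[H^{-1}]$ is contractible, so the obstruction vanishes. The extension $M\to N/S\simeq C$ is local. ∎

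*Proof of Theorem 1.3.* By Proposition 4.2 and Theorem 3.2, an even shift of the given complex is locally equivalent to the complex of a knot. Connected sum with trefoils corrects the shift. ∎

## 5. Outlook

Our knots are very large, and we have made no attempt to control their classical invariants. We do not know whether $\mathcal S$ remains surjective on **topologically slice knots**.

The **isomorphism type of $\mathcal Z$** is still to be determined. By Theorem 1.3, every free summand found there lifts to a summand of the concordance group.

The argument uses little beyond the antiparallel twist and the action of dots. We expect it to carry over to **potentials of higher degree**, with $H$ replaced by $\partial w'(\alpha)$ for a root $\alpha$, but we have not proved this. Such an extension would not give all the classes studied in [LL19], some of which involve $\partial w''$ as well. Their geography remains open.
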